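# Logarithms and analyticity close to null and spatial infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vacuum Einstein equations are studied for Cauchy data which are analytic at spatial infinity. No symmetry, parity or smallness condition is imposed. In Newman–Unti coordinates the metric is shown to have a polyhomogeneous expansion at null infinity whose coefficients are analytic up to the set where null infinity meets the cylinder at spatial infinity. Its logarithmic terms are the sums of those produced by the transport equations on the cylinder, and the metric can be recovered from the expansion by an iterated summation. A continuation of the solution around null infinity in the complex domain then gives an alternative. If the transport equations produce no logarithm, the conformal metric is real-analytic across null infinity and across its intersection with the cylinder. Otherwise no conformal completion is smooth at any point of null infinity near spatial infinity.

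## 1 Introduction

Friedrich [4] represented spatial infinity by a cylinder $I$, on which the field equations reduce to a hierarchy of transport equations. Their solutions usually contain logarithms at the critical set $I^+$, where $I$ meets future null infinity $\mathscr I^+$. Valiente Kroon [15] asked what these logarithms imply at $\mathscr I^+$ itself. For the spin-2 field on Minkowski spacetime, he showed that the condition on the linearised Cotton tensor which removes them from $I$ also removes them from the expansion at $\mathscr I^+$. He assumed that a polyhomogeneous expansion exists and that its coefficients are tangentially smooth up to $I^+$, and he left the nonlinear problem open. Friedrich [5] then found estimates which give smoothness of the linear field without these assumptions.

The Einstein equations produce further logarithms on $I$ [16]. Their relation to expansions at $\mathscr I^+$ was worked out formally in [7], and the passage between $I^+$ and $\mathscr I^+$, in both directions, is singled out as a difficulty in [17]. Hintz and Vasy [8] proved that polyhomogeneous data with a Schwarzschildean leading term have polyhomogeneous developments; see also Kadar and Kehrberger [9]. These are asymptotic statements. They do not exclude a logarithmic coefficient which vanishes to infinite order at $I^+$, or on part of $\mathscr I^+$, without being zero. Nor do they give analyticity of a smooth $\mathscr I^+$.

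Here we treat the full vacuum equations for all data that are analytic at infinity. The main result is Theorem 2. It derives the nonlinear counterparts of the assumptions of [15] from the data, with analytic instead of smooth coefficients. It also shows that three properties are equivalent: smoothness at a single point of $\mathscr I^+$, absence of logarithms on the cylinder, and analyticity across $\mathscr I^+\cup I^+$. In the linear case this strengthens the conclusions of [15, 5] to analyticity (Corollary 2).

The idea is to continue the solution once around $\mathscr I^+$ in the complex domain. Logarithms are then detected by the monodromy, and when it is trivial $\mathscr I^+$ is a removable singularity. The continuation needs bounds which are uniform in the order of the transport equations. For these we combine the favourable sign at high orders, used by Friedrich in [5], with the classical device of a decreasing radius of analyticity [13, 3]. We work in the gauge of Newman and Unti [12], not in the conformal Gauss gauge of [4]. As in the stability proof of Luk, Oh and Warnick [10], the gauge is not normalised at infinity, and the resulting growth of the metric coefficients is treated as a perturbation.

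## 2 Spacetime close to null and spatial infinity

Let $(h_{ab},\chi_{ab})$ solve the vacuum constraints on the exterior $S$ of a ball in $\mathbb R^3$, with polar coordinates $(R,\theta)$. We call the data *analytic at infinity* if the Cartesian components
$$h_{ab}-\delta_{ab},\qquad R\,\chi_{ab}$$
extend to real-analytic functions of $(1/R,\theta)$ near $\{0\}\times S^2$ which vanish at $1/R=0$. This is assumed throughout. The class contains the time-symmetric data with analytic conformal metric of [4], among them the Brill–Lindquist data. It also contains boosted Kerr–Schild slices of the Kerr spacetime.

The signature is $(+,-,-,-)$. Let $u$ be constant on the outgoing null hypersurfaces issuing from the spheres $R=\text{const}$, with $u=-R$ on $S$. Their generators will be called *rays*. Put $l=\operatorname{grad}u$. Extend $r=R$ and $\theta$ off $S$ by $l(r)=1$ and $l(\theta)=0$, and define
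$$z=-\frac1u,\qquad x=\frac1{zr}.$$
The metric takes the form
$$r^{-2}g=-A\,\frac{dz^2}{z^2}-2\,dx\,\frac{dz}{z}-q_{CD}\Big(d\theta^C-B^C\frac{dz}z\Big)\Big(d\theta^D-B^D\frac{dz}z\Big).\tag{1}$$
We write $G=(A,B,q)$. The relevant sets are
$$S=\{x=1\},\quad I=\{z=0,\ x>0\},\quad \mathscr I^+=\{x=0,\ z>0\},\quad I^+=\{x=z=0\}.$$

In Minkowski spacetime $A=x(2-x)$, $B=0$, and $q$ is the round metric. There $x$ and $z/(2-x)$ are the variables $1-\tau$ and $\rho$ of [15]. From now on $\rho$ and $\tau$ denote spin coefficients.

## 3 The vacuum equations in the Newman–Unti gauge

On $S$, let $n$ be the second null normal of the spheres, with $g(l,n)=1$. Obtain $m$ from a normalised complex null vector $m_0$ of the round sphere by the positive symmetric isometry between the round and the induced metric. Propagate the tetrad parallelly along $l$. Then $\kappa=\epsilon=\pi=0$, $\rho$ is real, and $\tau=\bar\alpha+\beta$.

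As in [4], we consider all choices of $m_0$ at once, so that spin-weighted quantities become functions on $SU(2)$. The horizontal lifts $\eth,\bar\eth$ of $m_0,\bar m_0$ are left-invariant vector fields, and $\eth^*=-\bar\eth$ in $L^2$. We have
$$D=\partial_r,\qquad \delta=\omega\,\partial_r+r^{-1}e,\qquad \Delta=\partial_u+U\partial_r+z\,b,$$
$$e=(1+\xi_1)\eth+\xi_2\bar\eth,\qquad b=\xi_3\bar\eth+\bar\xi_3\eth .$$
The round connection form, evaluated on $\bar m,m,n$, is subtracted from $\alpha,\beta,\gamma$. This leaves the following equations of [11, 12] unchanged in form:
$$\begin{gathered}
D\rho=\rho^2+|\sigma|^2,\quad D\sigma=2\rho\sigma+\Psi_0,\quad D\alpha=\rho\alpha+\bar\sigma\beta,\quad D\beta=\rho\beta+\sigma\alpha+\Psi_1,\\
D\gamma=\tau\alpha+\bar\tau\beta+\Psi_2,\quad D\lambda=\rho\lambda+\bar\sigma\mu,\quad D\mu=\rho\mu+\sigma\lambda+\Psi_2,\quad D\nu=\tau\lambda+\bar\tau\mu+\Psi_3,\\
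[D,\delta]=\rho\delta+\sigma\bar\delta-\tau D,\qquad [D,\Delta]=\bar\tau\delta+\tau\bar\delta-(\gamma+\bar\gamma)D,
\end{gathered}\tag{2}$$
and, for $k=0,\dots,3$,
$$\begin{aligned}
D\Psi_{k+1}-\bar\delta\Psi_k&=(4-k)\rho\Psi_{k+1}+(2k-4)\alpha\Psi_k-k\lambda\Psi_{k-1},\\
\Delta\Psi_k-\delta\Psi_{k+1}&=\big((4-2k)\gamma-(k+1)\mu\big)\Psi_k+\big((2k-2)\beta-(4-k)\tau\big)\Psi_{k+1}\\&\qquad+k\nu\Psi_{k-1}+(3-k)\sigma\Psi_{k+2}.
\end{aligned}\tag{3}$$

Put $t=-\log x$, $y=x^{1/4}$ and $N=z\partial_z$. In the coordinates $(z,t)$ one has $r\partial_r=\partial_t$ and $\partial_u=z(N+\partial_t)$. Define new unknowns by
$$\begin{gathered}
r\rho=-1+y^2\hat\rho,\quad r\sigma=y^2\hat\sigma,\quad r(\alpha,\beta,\tau)=(\hat\alpha,\hat\beta,\hat\tau),\quad (\gamma,\nu)=z(\hat\gamma,\hat\nu),\\
r\lambda=y^{-2}\hat\lambda,\quad r\mu=-\tfrac12+y^{-2}\hat\mu,\quad \omega=y^{-1}\hat\omega,\quad U=-\tfrac12+y^{-4}\hat U,\\
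r^2\Psi_k=y^{3-2k}\psi_k,\qquad \eta=\hat U+\hat\gamma+\bar{\hat\gamma}.
\end{gathered}$$
They all vanish in Minkowski spacetime. Equations (2) become
$$\begin{aligned}
(\partial_t+\tfrac12)\hat\rho&=y^2(\hat\rho^2+|\hat\sigma|^2), &
(\partial_t+\tfrac12)\hat\sigma&=2y^2\hat\rho\hat\sigma+y\psi_0,\\
\partial_t\hat\alpha&=y^2(\hat\rho\hat\alpha+\bar{\hat\sigma}\hat\beta), &
\partial_t\hat\beta&=y^2(\hat\rho\hat\beta+\hat\sigma\hat\alpha)+y\psi_1,\\
(\partial_t+\tfrac12)\hat\lambda&=y^2(\hat\rho\hat\lambda+\bar{\hat\sigma}\hat\mu)-\tfrac12y^4\bar{\hat\sigma}, &
(\partial_t+\tfrac12)\hat\mu&=y^2(\hat\rho\hat\mu+\hat\sigma\hat\lambda)-\tfrac12y^4\hat\rho+y\psi_2,\\
\partial_t\hat\gamma&=y^4(\hat\tau\hat\alpha+\bar{\hat\tau}\hat\beta)+y^3\psi_2, &
\partial_t\hat\nu&=y^2(\hat\tau\hat\lambda+\bar{\hat\tau}\hat\mu)-\tfrac12y^4\bar{\hat\tau}+y\psi_3,\\
\partial_te&=y^2(\hat\rho e+\hat\sigma\bar e), &
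\partial_tb&=y^4(\hat\tau\bar e+\bar{\hat\tau}e),\\
(\partial_t+\tfrac54)\hat\omega&=y^2(\hat\rho\hat\omega+\hat\sigma\bar{\hat\omega})-y\hat\tau, &
(\partial_t+1)\eta&=y^3(\hat\tau\bar{\hat\omega}+\bar{\hat\tau}\hat\omega)+\partial_t(\hat\gamma+\bar{\hat\gamma}).
\end{aligned}$$

Let $v=(\hat\rho,\hat\sigma,\hat\alpha,\hat\beta,\hat\gamma,\hat\lambda,\hat\mu,\hat\nu,\hat\omega,\xi_1,\xi_2,\xi_3,\eta)$, $\psi=(\psi_0,\dots,\psi_4)$ and $w=(v,\psi)$. Complex conjugates are adjoined as further unknowns, and their equations are understood. After substituting for $\partial_t\hat\gamma$ in the last equation, the system reads
$$(\partial_t+\Lambda)v=yF(y,w).\tag{4}$$
Here $\Lambda$ is diagonal with entries in $\{0,\frac12,1,\frac54\}$. The function $F$ is a polynomial, affine in $\psi$, with $F(y,0)=0$.

With $c_k=(11-2k)/4$, the Bianchi equations (3) become
$$\begin{aligned}\big(\partial_t+\tfrac{7-2k}4\big)\psi_{k+1}={}&y^2\bar e\,\psi_k+y\bar{\hat\omega}(\partial_t-c_k)\psi_k\\&+y^2\big[(4-k)\hat\rho\psi_{k+1}+(2k-4)\hat\alpha\psi_k-k\hat\lambda\psi_{k-1}\big],\end{aligned}\tag{5$_k$}$$
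$$\begin{aligned}
&\big(1-\tfrac12y^4+\hat U\big)(\partial_t-c_k)\psi_k+\big(N+2+b-(4-2k)\hat\gamma\big)\psi_k\\
&\quad=y^2e\,\psi_{k+1}+y\hat\omega(\partial_t-c_{k+1})\psi_{k+1}+\tfrac{k+1}2y^4\psi_k\\
&\qquad+y^2\big[k\hat\nu\psi_{k-1}-(k+1)\hat\mu\psi_k+\big((2k-2)\hat\beta-(4-k)\hat\tau\big)\psi_{k+1}+(3-k)\hat\sigma\psi_{k+2}\big].
\end{aligned}\tag{6$_k$}$$

We shall use two reductions of these equations. An *admissible term* is an expression $H(y,v)Xw$, where $X\in\{1,N,\eth,\bar\eth\}$ and the matrix $H$ is holomorphic and bounded for $|y|^4<3/2$ and small $v$. It is called *nonlinear* if $H(y,0)=0$.

For the first reduction, form the five sums $(6_k)+(5_{k-1})$, $k=0,\dots,4$, omitting the equations that do not exist. Put
$$\Pi=\operatorname{diag}(1,1,1,1,0),\quad \mathbf A=(1-\tfrac12y^4)\Pi+\operatorname{diag}(0,1,1,1,1),\quad \mathbf B=\operatorname{diag}(-\tfrac34,\tfrac32,\tfrac32,\tfrac32,\tfrac14).$$
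The coefficient of $\partial_t\psi$ is $\mathbf A+\hat U\Pi$ plus $y$ times a matrix linear in $\hat\omega,\bar{\hat\omega}$. Multiply by the matrix which turns this coefficient into $\mathbf A$. That matrix has the form $1+\Pi M_0+yM_1$, where $M_0$ is diagonal and $M_0,M_1$ vanish at $v=0$. Every term of (5), (6) without a factor $y$ is diagonal, and the nonlinear ones occur only in (6). We therefore obtain
$$\mathbf A\partial_t\psi+(\Pi N+\mathbf B-y^2\mathcal D+y^4\mathbf C)\psi=\Pi R_0+yR_1 .\tag{7}$$
Here $\mathbf C$ is constant, and $(\mathcal D\psi)_k=\eth\psi_{k+1}+\bar\eth\psi_{k-1}$ is skew-adjoint. The expressions $R_0$ and $R_1$ are sums of nonlinear admissible terms, of the form $HX\Pi\psi$ and $HX\psi$ respectively.

For the second reduction, solve $(5_0),\dots,(5_3)$ and $(6_0)$ for $\partial_t\psi$. This gives
$$\big(\partial_t+\tfrac{7-2k}4\big)\psi_{k+1}=yF_{k+1},\qquad \big(\partial_t+N-\tfrac34+\mathcal P(v)\big)\psi_0=yF_0,\tag{8}$$
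where the $F_k$ are sums of admissible terms and
$$\mathcal P(v)=(1+\hat U)^{-1}(N+2+b-4\hat\gamma)-(N+2).$$

### 3.1 Initial data

**Lemma 1.** *The Cauchy data determine $w|_{t=0}$. It is real-analytic near $\{z=0\}\times SU(2)$ and vanishes at $z=0$.*

*Proof.* The tetrad on $S$ is an analytic function of $h_{ab}$ and of the point of $SU(2)$. The derivatives of $(u,r,\theta)$ are known along $S$ and along $l$, so the frame coefficients are known. The covariant derivatives of the tetrad along $S$ are given by $(h,\chi)$, and those along $l$ vanish. This determines the spin coefficients. The Gauss and Codazzi equations give the $\Psi_k$.

By scaling, each component of $w|_{t=0}$ is an analytic function on $SU(2)$ depending analytically on $h_{ab}$, $R\chi_{ab}$ and their derivatives of order at most two along $R\partial_R$ and $S^2$. At $z=0$ these arguments are those of flat data. ∎

## 4 The transport equations at spatial infinity

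Insert a formal series $w=\sum_{p\ge1}w^{[p]}(t)z^p$ into (4) and (7). The nonlinear terms at order $p$ involve only lower orders. Hence $w^{[p]}$ solves a linear symmetric hyperbolic system on $[0,\infty)\times SU(2)$, and it is uniquely determined and smooth. These systems are the transport equations on $I$.

### 4.1 An estimate up to null infinity

Let $L=-\sum Z_a^2$ be the bi-invariant Laplacian of $SU(2)$, written with right-invariant fields $Z_a$ and scaled so that $\|\eth f\|\le\|L^{1/2}f\|$. Put
$$|f|_\ell^2=\|(1+L)L^{\ell/2}f\|^2=\sum_{a_1,\dots,a_\ell}\|(1+L)Z_{a_1}\cdots Z_{a_\ell}f\|^2,$$
with $L^2$ norms. Since $H^2(SU(2))$ is an algebra,
$$|fg|_\ell\le C\sum_{\ell'}\binom{\ell}{\ell'}|f|_{\ell'}|g|_{\ell-\ell'},\qquad |\eth f|_\ell,\ |\bar\eth f|_\ell\le|f|_{\ell+1}.$$
For a series $f$ and $0<\varepsilon,s\le1$, define
$$[f]_{p,\ell}=\varepsilon^ps^{p+\ell}\frac{p!}{(p+\ell)!}\,|f^{[p]}|_\ell .$$
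Note that $[Nf]_{p,\ell}=p[f]_{p,\ell}$.

**Lemma 2.** *Let $H$ and $f$ be series without constant term. With sums over $p'+p''=p$, $\ell'+\ell''=\ell$, $p',p''\ge1$,*
$$[Hf]_{p,\ell}\le C\sum[H]_{p',\ell'}[f]_{p'',\ell''},$$
$$[H\eth f]_{p,\ell}\le\frac Cs\sum\min\big\{p''+\ell''+1,\ 2(p'+\ell')p''\big\}\,[H]_{p',\ell'}[f]_{p'',\ell''+1}.$$
*The same holds with $\bar\eth$.*

*Proof.* In the first inequality, the Leibniz coefficient and the weights combine to
$$\Theta=\binom\ell{\ell'}\binom p{p'}\Big/\binom{p+\ell}{p'+\ell'},$$
and $\Theta\le1$ by Vandermonde's identity. In the second there is an additional factor $(p''+\ell''+1)/s$. The same identity gives
$$(p''+\ell''+1)\Theta=(p'+\ell')\frac{p''+1}{p'}\binom\ell{\ell'}\binom p{p'-1}\Big/\binom{p+\ell}{p'+\ell'-1}\le2(p'+\ell')p''.\qquad∎$$

**Proposition 1.** *There are $s_0,K,C>0$ such that, with $s(t)=s_0e^{-K(1-y)}$ and all sufficiently small $\varepsilon$,*
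$$\sum_{p,\ell}\Big((p+\ell)\sup_{t\ge0}[v]_{p,\ell}+\sup_{t\ge0}[\psi]_{p,\ell}\Big)\le C\varepsilon .\tag{9}$$

We write $s_\infty=s_0e^{-K}$.

*Proof.* By Lemma 1, $|w^{[p]}(0)|_\ell\le C_0^{p+\ell}\ell!$ for some $C_0\ge1$. With $s_0=1/(2C_0)$ it follows that
$$\sum_{p,\ell}(p+\ell)[w]_{p,\ell}(0)\le C\varepsilon.$$

Differentiating the weight produces the damping $K(p+\ell)y/4$. Fix $K$ so large that this absorbs the part of $yF$ linear in $v$, the term $y^4\mathbf C$, and $\partial_t\mathbf A$. If $F'$ is the nonlinear part of $F$, equation (4) gives
$$\partial_t[v]_{p,\ell}+(p+\ell)y[v]_{p,\ell}\le y\big(C[\psi]_{p,\ell}+[F']_{p,\ell}\big).$$

Let $f$ be $(1+L)L^{\ell/2}\psi^{[p]}$ multiplied by its weight, so that $\|f\|=[\psi]_{p,\ell}$. The operator $\mathcal D$ is skew-adjoint and commutes with $L$. Also $\mathbf A\ge\frac12$, and $p\Pi+\mathbf B\ge\frac p4\Pi$ for $p\ge1$. Thus (7) gives
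$$\tfrac12\partial_t\langle\mathbf Af,f\rangle+\tfrac p4\|\Pi f\|^2+(p+\ell)y\|f\|^2\le[R_0]_{p,\ell}\|\Pi f\|+y[R_1]_{p,\ell}\|f\|.$$

Define
$$E_{p,\ell}=(p+\ell)\sup[v]_{p,\ell}+\sup[\psi]_{p,\ell}+\Big(\int_0^\infty\big(p[\Pi\psi]_{p,\ell}^2+(p+\ell)y[\psi]_{p,\ell}^2\big)dt\Big)^{1/2}.$$
Integrating the two inequalities and using Cauchy–Schwarz, we find
$$E_{p,\ell}\le C\Big((p+\ell)[w]_{p,\ell}(0)+\sup[F']_{p,\ell}+\frac{\|[R_0]_{p,\ell}\|_{L^2(dt)}}{p^{1/2}}+\frac{\|[R_1]_{p,\ell}\|_{L^2(y\,dt)}}{(p+\ell)^{1/2}}\Big).\tag{10}$$

Put $S_P=\sum_{p\le P}\sum_\ell E_{p,\ell}$, with $S_0=0$, and suppose that $S_{P-1}$ is small. By Lemma 2, $\sum(p+\ell)\sup[\,\cdot\,]_{p,\ell}$ is an algebra norm up to a constant. So each coefficient $H(y,v)$ of a nonlinear term, truncated at order $P-1$, has norm at most $CS_{P-1}$. We estimate the last three terms of (10).

- The term $F'$ contains no derivatives, and the first inequality of Lemma 2 applies.
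- In $R_0$, use the second entry of the minimum in Lemma 2. Every choice of $X$ costs at most $C(p'+\ell')p''$. The factor $p'+\ell'$ is contained in the norm of $H$. What remains is $p''p^{-1/2}\le(p'')^{1/2}$, the weight of $\Pi\psi$ in $E$.
- In $R_1$, use the first entry. The cost is at most $C$ times the sum of the two indices of the factor $[\psi]$, and this sum is at most $p+\ell$. After division by $(p+\ell)^{1/2}$, its square root remains. This is the weight of $\psi$ in $L^2(y\,dt)$.

Summing the convolutions, we obtain
$$S_P\le C_1\varepsilon+C_2S_{P-1}^2,$$
with $C_1,C_2$ independent of $P$ and $\varepsilon$. For small $\varepsilon$, induction gives $S_P\le2C_1\varepsilon$ for all $P$. ∎

### 4.2 Continuation around null infinity

**Lemma 3.** *There is $c>0$ with the following property. Let $\mathcal K\subset\{\operatorname{Re}t\ge-\frac14\}$ be a compact convex set with non-empty interior and diameter at most $d$. Suppose that it contains a real point $t_1\ge0$, and that $\int_{t_1}^t|y|^2|dt'|\le c$ along the segment to every $t\in\mathcal K$. Then each $w^{[p]}$ extends holomorphically to the interior of $\mathcal K$, and*
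$$\sup_{\mathcal K}|w^{[p]}|_\ell\le C_d^{\,p}\,(6/s_\infty)^\ell\,\ell!\,,$$
*where $C_d$ depends only on $d$ and the data.*

*Proof.* Let $K_1,K_2$ be large constants, and put $c=1/(2K_1)$. In the definition of $[\,\cdot\,]_{p,\ell}$ replace $s$ and $\varepsilon$ by
$$s_\infty\exp\Big(-K_1\int_{t_1}^t\big(|y|^2+c/d\big)|dt'|\Big)\ge s_\infty/3,\qquad \varepsilon e^{-K_2|t-t_1|}.$$
Consider the Banach space of series without constant term whose coefficients are continuous on $\mathcal K$ and holomorphic inside, with norm $\sum\sup_{\mathcal K}[f]_{p,\ell}$. Integration along segments gives
$$\sup_{\mathcal K}\Big[\int_{t_1}^tf\Big]_{p,\ell}\le\sup_{\mathcal K}\frac{[f]_{p,\ell}}{K_1(p+\ell)(|y|^2+c/d)+K_2\,p}.$$

Solve (4) and (7) for $\partial_tw$. The linear terms other than $y^2\mathbf A^{-1}\mathcal D\psi$ are bounded by $Cp[w]_{p,\ell}$. That term is bounded by $C|y|^2(p+\ell)s_\infty^{-1}[w]_{p,\ell+1}$. By Lemma 2, the nonlinear terms and their differences lose at most a factor $C(p+\ell)/s_\infty$. On a small ball of radius $\varrho$, the Picard map with initial value $w(t_1)$ therefore has Lipschitz constant at most
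$$\frac C{K_2}+\frac C{K_1s_\infty}+\frac{C\varrho\,d}{s_\infty}.$$
Choose $K_1,K_2$ independently of $d$, and then $\varrho$, so that this is below $\frac12$.

By (9), the constant function $w(t_1)$ has norm at most $C\varepsilon$. This is below $\varrho/2$ when $\varepsilon$ is small in terms of $d$, and then the map has a fixed point. Its coefficients solve the transport equations, which are ordinary differential equations on each eigenspace of $L$. They therefore agree with the $w^{[p]}$ for real $t$. The stated bound follows from $(p+\ell)!/p!\le2^{p+\ell}\ell!$. ∎

The lemma applies to three families of sets:

- discs of a fixed small radius about any $t_1\ge0$;
- discs of any fixed radius about all sufficiently large $t_1$;
- the triangles with vertices $T\pm iH$ and $t_1=T+H$, for every $H>0$, where $T$ is fixed with $2\sqrt2\,e^{-T/2}\le c$.

Increase $T$ if necessary, and put $x_0=e^{-T}$. Two conclusions follow.

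**(α)** Each $w^{[p]}$ is holomorphic in the half-plane $\operatorname{Re}t>T$, with values in the analytic functions on $SU(2)$. It is bounded as $\operatorname{Re}t\to\infty$ in every horizontal strip.

**(β)** There is $z_*>0$ such that $w=\sum w^{[p]}z^p$ is holomorphic and uniformly small for $|z|<z_*$, for angles in a complex neighbourhood of $SU(2)$, and for $t$ in a neighbourhood of $[0,\infty)$ containing the half-strip
$$\Sigma=\{\operatorname{Re}t>T,\ |\operatorname{Im}t|<2\pi\}.$$

We may decrease $z_*$ finitely many times below.

The sum in (β) describes the development of the data. Indeed, near a point of $S$ with $0<z<z_*$ the data have an analytic vacuum development, by the Cauchy–Kovalevskaya theorem. Its quantities $w$ solve (4) and (7) with the same initial values, so they coincide with our sum near that point. The spin-weight relations, the vacuum equations, and all of (5) and (6) are analytic identities for $w$. They therefore hold on the whole connected region $\{0<z<z_*,\ t\ge0\}$. In particular $w$ satisfies (8).

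Computing the inverse metric from the tetrad gives
$$A=x\big(2-x+2\hat U-2x|\omega|^2\big),\quad B=b-x(\bar\omega e+\omega\bar e),\quad q^{-1}=e\otimes\bar e+\bar e\otimes e .\tag{11}$$
Since $\omega=y^{-1}\hat\omega$, the quantities $A/x$, $B$, $q$ are uniformly close to their Minkowskian values for real $t$. Moreover $G=\sum_{p\ge0}G^{[p]}z^p$ is bounded and holomorphic on the domain in (β). By (1), $t$ is a time function, and causal curves satisfy
$$0\le d\log z/dt\le2x/A\le3.$$
Thus every past-inextendible causal curve in the region reaches $S$, and the region is a future development of $\{R>1/z_*\}$.

### 4.3 The logarithms on the cylinder

Put $W=y^{\mathsf d}w$, where $\mathsf d$ is the diagonal matrix with entries
$$2\ \text{ for }\hat\rho,\hat\sigma;\qquad -2\ \text{ for }\hat\lambda,\hat\mu;\qquad -1\ \text{ for }\hat\omega;\qquad 3-2k\ \text{ for }\psi_k;$$
and $0$ otherwise. This undoes the fractional powers in the definition of $w$. The equations for $W$ have coefficients rational in $x$, so they are invariant under the *monodromy* $(\mathsf TW)(t)=W(t+2\pi i)$.

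Consider the homogeneous part of (4) and (8) at order $p$, restricted to an eigenspace of $L$. It has the form
$$(\partial_t+\Lambda_p)f=y\,\mathcal L(y)f,$$
with $\mathcal L$ holomorphic at $y=0$. The matrix $\Lambda_p$ is diagonal. Its entries are those of $\Lambda$, together with $(7-2k)/4$ for $\psi_{k+1}$ and $p-\frac34$ for $\psi_0$. Inspection shows that *$\Lambda_p+\mathsf d/4$ has integer entries*.

The point $y=0$ is a regular singular point. Each solution is therefore a convergent sum of integer powers of $y$ times polynomials in $t$ [2, Ch. 4]. Since $\Lambda_p$ is diagonal, the leading term of a non-zero solution is $e^{-at}f_0$, with $f_0$ constant and $\Lambda_pf_0=af_0$. By the integrality, $y^{\mathsf d}e^{-at}f_0$ is invariant under $\mathsf T$. So $\mathsf T-1$ either annihilates the solution or strictly raises its leading exponent. If $n_0$ is the number of components of $w$, there are at most $n_0$ possible exponents. Hence $(\mathsf T-1)^{n_0}$ annihilates all homogeneous solutions, on every eigenspace.

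A function on the half-plane is annihilated by a power of $\mathsf T-1$ exactly when it is a polynomial in $t$ with $2\pi i$-periodic coefficients. To see this, suppose that $(\mathsf T-1)^{j+1}f=0$. Subtracting $t^j(\mathsf T-1)^jf/(j!\,(2\pi i)^j)$ lowers $j$ by one.

Suppose now that all $W^{[p']}$ with $p'<p$ are such polynomials. Then so is the source term at order $p$, and it is annihilated by some $(\mathsf T-1)^j$. Thus $(\mathsf T-1)^jW^{[p]}$ solves the homogeneous system, and $(\mathsf T-1)^{j+n_0}W^{[p]}=0$. By induction, every $W^{[p]}$ is a polynomial in $\log x$ whose coefficients are holomorphic in $0<|x|<x_0$.

By (α) these coefficients grow at most like a power of $1/|x|$, so they are meromorphic at $x=0$. By (11), each $G^{[p]}$ is a polynomial in $x$ and the $W^{[p']}$, and it is bounded as $x\to0$. We have proved the following.

**Theorem 1.** *Each coefficient $G^{[p]}$ of the metric on the cylinder is a polynomial in $\log x$, with coefficients holomorphic in the disc $|x|<x_0$ and analytic in $\theta$. The radius $x_0$ does not depend on $p$. In particular,*
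$$G^{[p]}=\sum_{i\ge0}\sum_{j=0}^{j_p}G^{[p]}_{ij}(\theta)\,x^i\log^jx\qquad(0<x<x_0),\tag{12}$$
*and $G^{[p]}_{0j}=0$ for $j\ge1$.*

## 5 Polyhomogeneous expansions and analyticity

### 5.1 The main theorem

We say that the development is *smooth at the end of a ray* if the following holds. Some neighbourhood of a final segment of the ray is the interior of a smooth manifold with boundary. On this manifold $\Omega^2g$ extends to a smooth Lorentzian metric, for some boundary defining function $\Omega$, and the ray has an end point on the boundary. This is a local form of Penrose's condition [14]. The completion need not be related to our coordinates.

**Theorem 2.** *Let vacuum Cauchy data be analytic at infinity. There are $z_*,x_0>0$ such that their development contains the region $\{0<z<z_*,\ 0<x\le1\}$, with metric (1), and the following statements hold.*

*(i) As $x\to0$ there is an asymptotic expansion*
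$$G\sim\sum_{i\ge0}\sum_{j=0}^{J_i}G_{ij}(z,\theta)\,x^i\log^jx ,\tag{13}$$
*which is uniform in $|z|<z_*$ and may be differentiated term by term. Its coefficients are analytic up to and including $I^+$, and they are the sums of the coefficients on the cylinder:*
$$G_{ij}(z,\theta)=\sum_{p\ge0}G^{[p]}_{ij}(\theta)\,z^p,\qquad|z|<z_*.\tag{14}$$
*The expansion determines the metric. For $0<x<x_0$,*
$$G=\sum_pz^p\Big(\sum_{i,j}G^{[p]}_{ij}\,x^i\log^jx\Big),\tag{15}$$
*where both the inner and the outer series converge.*

*(ii) The following are equivalent.*

- *(a) The development is smooth at the end of one ray with $0<z<z_*$.*
- *(b) No logarithm occurs on the cylinder: $G^{[p]}_{ij}=0$ for all $p$, $i$ and all $j\ge1$.*
- *(c) $G$ extends analytically to $\{|z|<z_*,\ |x|<x_0\}\times S^2$, that is, across $\mathscr I^+$ and $I^+$.*

The existence of the region was shown in §4.2, and (15) follows from (β) and Theorem 1. We prove the rest in five steps.

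**The base step.** For constant $s$, put $\|f\|_s=\sum[f]_{p,\ell}$. Let $\mathcal B$ be the Fréchet algebra of series with $\|f\|_s<\infty$ for all $s<s_\infty$. The operators $N,\eth,\bar\eth$ are continuous on $\mathcal B$. Its elements are analytic for $|z|<\varepsilon s_\infty/2$, and we take $z_*$ below this number.

By (9), $w(t)$ is bounded in $\mathcal B$. By (4), $v(t)=v_\infty+O(y)$ for some $v_\infty\in\mathcal B$, because the non-zero entries of $\Lambda$ exceed $\frac14$. The limit inherits the bound (9). Fix $\varepsilon$ so small that Lemma 2 gives, for $\mathcal P_\infty=\mathcal P(v_\infty)$ and every series $f$ without constant term,
$$\|\mathcal P_\infty f\|_s\le\tfrac14\|Nf\|_s,\qquad s_\infty/2\le s<s_\infty .\tag{16}$$
The operator $\mathcal P_\infty$ is independent of $t$ and raises the order in $z$.

Say that $f(t)$ *has an expansion to order $M$* if
$$f=\sum_{0\le i<M}y^iP_i(t)+O(y^{M'})\quad\text{in }\mathcal B,\text{ for every }M'<M,$$
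where the $P_i$ are polynomials with coefficients in $\mathcal B$. Being bounded, $w$ has an expansion to order $0$.

**The general step.** Suppose that $w$ has an expansion to order $M$. Then so has every admissible term, by Taylor expansion of $H$ at $(0,v_\infty)$. The right-hand sides of (4) and (8) therefore have expansions to order $M+1$.

Let $4a$ be a non-negative integer. If $(\partial_t+a)f$ has an expansion to order $M+1$, then so has $f$. To see this, integrate the explicit terms exactly. Integrate the remainder from $t=0$ if $4a\ge M+1$, and from $t=\infty$ otherwise. This gives expansions to order $M+1$ for $v$ and $\psi_1,\dots,\psi_4$.

It remains to treat $\psi_0$, which satisfies
$$\big(\partial_t+N-\tfrac34+\mathcal P_\infty\big)\psi_0=yF_0-\big(\mathcal P(v)-\mathcal P_\infty\big)\psi_0 .$$
The coefficients of $\mathcal P(v)-\mathcal P_\infty$ are $O(y)$ and have expansions to order $M+1$. So the right-hand side has an expansion to order $M+1$.

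The coefficients $\psi_0^{[p]}$ with $p\le M+2$ satisfy a triangular system of equations of the kind just considered, with $a=p-\frac34$. They have expansions to order $M+1$, and we move them to the right-hand side.

On series starting at order $z^{M+3}$, inequality (16) shows that
$$\big\|\mathcal P_\infty\big(N-\tfrac{3+i}4\big)^{-1}\big\|\le\tfrac13\qquad(0\le i\le M).$$
Thus $\mathcal Q_i=N-\frac{3+i}4+\mathcal P_\infty$ is invertible there. A term $y^iP_i(t)$ on the right-hand side is removed by subtracting from the unknown the finite sum
$$y^i\sum_j(-1)^j\mathcal Q_i^{-j-1}\partial_t^jP_i .$$
By (16), the remainder $f$ then satisfies
$$\partial_t\|f\|_s\le-\tfrac34\|Nf\|_s+\tfrac34\|f\|_s+O(y^{M'})\le-\tfrac34(M+2)\|f\|_s+O(y^{M'})$$
for every $M'<M+1$. Since $\frac34(M+2)>\frac14(M+1)$, it follows that $f=O(y^{M'})$. This completes the induction.

**Identification of the two expansions.** The function $w$ has expansions to all orders. The equations show that its $t$-derivatives do too, so the expansions may be differentiated term by term. By (11), $G$ has an expansion of the same kind, with coefficients in $\mathcal B$. Taking its coefficient of $z^p$ gives an asymptotic expansion of $G^{[p]}$, which must be (12). Hence only integer powers of $x=y^4$ occur, and (14) holds. This proves (i).

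**From one ray to the cylinder.** Assume (a). The vacuum equations imply that the boundary is null, and that on it the Hessian of $\Omega$ with respect to $\Omega^2g$ is proportional to the metric [14]. The ray meets the boundary transversally, since a null geodesic tangent to the boundary would be one of its generators. All nearby rays therefore reach the boundary too, depending smoothly on $(u,\theta)$.

Along these rays let $\zeta$ be the affine parameter of $\Omega^2g$ which vanishes on the boundary and satisfies $dr/d\zeta=-\Omega^{-2}$. The condition on the Hessian gives $\partial_\zeta^2\Omega=0$ at $\zeta=0$. Consequently $\Omega^{-2}$ has no $\zeta^{-1}$ term, and $r\zeta$ and $r\Omega$ are smooth and positive up to $\zeta=0$. We may thus use $(z,x,\theta)$ as parameters in place of $(u,\zeta,\theta)$.

Pulling back $\Omega^2g$ shows that $r^{-2}g$ is smooth up to $x=0$ for $(z,\theta)$ in an open set. Since $q$ is uniformly non-degenerate, $G$ is smooth there. The $G_{ij}$ with $j\ge1$ vanish on this open set. They are analytic, so they vanish identically, and (14) gives (b).

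**From the cylinder to analyticity.** Assume (b). By Theorem 1, every $G^{[p]}$ is $2\pi i$-periodic in $t$. By (β), their series converges on the half-strip $\Sigma$, whose width exceeds $2\pi$. Its sum $G$ therefore descends to a bounded holomorphic function on $0<|x|<x_0$, depending holomorphically on $z$ and the angles. Riemann's removable singularity theorem gives (c).

Finally, (c) implies (a) for every ray, with $\Omega=zx$. ∎

### 5.2 Consequences

**Corollary 1.** *If (b) fails, let $i_*$ be the least $i$ for which some $G^{[p]}$ contains a term $x^i\log^jx$ with $j\ge1$. Then $G$ is $C^{i_*-1}$ up to $\mathscr I^+\cup I^+$, and it is not $C^{i_*}$ near any point of this set with $z<z_*$.*

*Whether or not (b) holds, the radiation field $\lim_{r\to\infty}r\Psi_4$ exists and is analytic in $(z,\theta)$ up to $I^+$. If it vanishes on an open set, or to infinite order at $I^+$, it vanishes for all $z<z_*$.*

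*Proof.* The first statement follows from (13) and (14), because a non-zero $G_{i_*j}$ is non-zero on a dense set.

For the second, the equation for $\hat\omega$ gives $\hat\omega=O(y)$. The right-hand side of $(5_3)$ is then $O(y^2)$, so that $\partial_t(y^{-1}\psi_4)=O(y)$ in $\mathcal B$. Hence $r\Psi_4=zy^{-1}\psi_4$ converges in $\mathcal B$. ∎

We now return to the setting of [15]. The data there are linearisations about flat space of time-symmetric vacuum data whose conformal metric is analytic near the point at infinity $i$. Let $b_{abcd}$ be their linearised Cotton spinor. Theorem 1 of [15] states that the solutions of the transport equations extend analytically to the critical sets if and only if
$$D_{(a_sb_s}\cdots D_{a_1b_1}b_{abcd)}(i)=0,\qquad s=0,1,\dots\tag{17}$$

**Corollary 2.** *For such data, condition (17) alone implies that the rescaled spin-2 field extends analytically across $I^+$ and the adjacent part of $\mathscr I^+$. If (17) fails, the field is not smooth near any point of that part of $\mathscr I^+$.*

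*Proof.* The spin-2 equations are (5) and (6) with $v=0$, and the arguments above apply with (4) omitted. Up to their order and to factors analytic and non-zero at $x=0$, the components used in [15] are $z^{-1}x^{k-3}r^2\Psi_k$.

Under (17), their Taylor coefficients in $z$ are analytic at $x=0$. The components are then single-valued by (β), and they grow at most like a power of $1/|x|$. Their negative Laurent coefficients vanish at every order in $z$, so they are analytic at $x=0$.

Conversely, suppose that the field is smooth near one point. The analytic coefficients of all singular terms in its expansion then vanish on an open set, hence identically. So the solutions of the transport equations are analytic at $I^+$. By time symmetry they are analytic at the past critical set too, and (17) follows. ∎

**Concluding remarks.** Reversing time gives the same results at past null infinity. Formula (15) shows that two developments of the class considered, whose expansions agree on an open subset of $\mathscr I^+$, have the same metric near spatial infinity. When logarithms are present, we do not claim that (13) converges in its original order of summation.

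Condition (b) was formulated in the Newman–Unti gauge. We have not compared its individual coefficients with those of the conformal Gauss gauge, but Theorem 2 shows that the condition as a whole is equivalent to the geometric property (a). That property is known to hold for static and stationary data [6, 1]. Which other data possess it is the subject of the conjectures in [16, 17], and is not decided here.

## References

1. A. Aceña and J. A. Valiente Kroon, *Conformal extensions for stationary spacetimes*, Class. Quantum Grav. **28**, 225023 (2011).
2. E. A. Coddington and N. Levinson, *Theory of ordinary differential equations*, McGraw–Hill, 1955.
3. C. Foias and R. Temam, *Gevrey class regularity for the solutions of the Navier–Stokes equations*, J. Funct. Anal. **87**, 359 (1989).
4. H. Friedrich, *Gravitational fields near space-like and null infinity*, J. Geom. Phys. **24**, 83 (1998).
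5. H. Friedrich, *Spin-2 fields on Minkowski space near space-like and null infinity*, Class. Quantum Grav. **20**, 101 (2003).
6. H. Friedrich, *Smoothness at null infinity and the structure of initial data*, arXiv:gr-qc/0304003.
7. E. Gasperín and J. A. Valiente Kroon, *Polyhomogeneous expansions from time symmetric initial data*, arXiv:1706.04227.
8. P. Hintz and A. Vasy, *Stability of Minkowski space and polyhomogeneity of the metric*, Ann. PDE **6**, 2 (2020).
9. I. Kadar and L. Kehrberger, *Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity*, arXiv:2501.09814.
10. J. Luk, S.-J. Oh and C. Warnick, *Stability of the Minkowski spacetime in Newman–Unti gauge*, arXiv:2606.31090.
11. E. T. Newman and R. Penrose, *An approach to gravitational radiation by a method of spin coefficients*, J. Math. Phys. **3**, 566 (1962).
12. E. T. Newman and T. W. J. Unti, *Behavior of asymptotically flat empty spaces*, J. Math. Phys. **3**, 891 (1962).
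13. T. Nishida, *A note on a theorem of Nirenberg*, J. Differential Geom. **12**, 629 (1977).
14. R. Penrose, *Zero rest-mass fields including gravitation: asymptotic behaviour*, Proc. Roy. Soc. Lond. A **284**, 159 (1965).
15. J. A. Valiente Kroon, *Polyhomogeneous expansions close to null and spatial infinity*, arXiv:gr-qc/0202001.
16. J. A. Valiente Kroon, *A new class of obstructions to the smoothness of null infinity*, Commun. Math. Phys. **244**, 133 (2004).
17. J. A. Valiente Kroon, *A rigidity property of asymptotically simple spacetimes arising from conformally flat data*, Commun. Math. Phys. **298**, 673 (2010).
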